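\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newenvironment{proof}{{\it Proof.}}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}

\newcommand{\F}{{\cal F}}
\newcommand{\V}{{\cal V}}
\newcommand{\R}{{\bf R}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\Isom}{{\rm Isom}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Isometry groups of smooth Lorentz manifolds:\\
geodesic foliations and the fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
D'Ambra proved that a compact simply connected analytic Lorentz manifold has a compact isometry group. We prove this for $C^\infty$ metrics, in every dimension. More generally, if a compact smooth Lorentz manifold has a noncompact isometry group, then a subgroup of index at most 2 of its fundamental group has an unbounded representation in $PSL(2,\R)$. The proof goes through a regularity theorem for Zeghib's lightlike geodesic foliations.
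\end{abstract}

\section{Introduction}

Throughout, $(M,g)$ is a compact connected Lorentz manifold of class $C^\infty$. Its isometry group need not be compact. Flat tori and compact quotients of $SL(2,\R)$ are the basic examples, and both have infinite fundamental group. D'Ambra \cite{DA} showed that an infinite fundamental group is necessary when $g$ is analytic.

Zeghib \cite{Z1,Z2} explained this by means of foliations. A divergent sequence of isometries produces a Lipschitz foliation by lightlike geodesic hypersurfaces. The main theorem of \cite{Z2} is a dichotomy for analytic $g$. Either $M$ is locally a warped product, or it carries at most two such foliations, and each of them becomes analytic after a change of the analytic structure of $M$. Haefliger's theorem then excludes simply connected manifolds. In this article we obtain the transverse rigidity of these foliations without analyticity.

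\subsection{Noncompact isometry groups and the fundamental group}

\begin{theorem}\label{main}
If $\Isom(M,g)$ is noncompact, then a subgroup of index at most $2$ of $\pi_1(M)$ admits a homomorphism to $PSL(2,\R)$ with unbounded image.
\end{theorem}

Property (T) passes to subgroups of finite index and gives a fixed point in the hyperbolic plane. Hence:

\begin{corollary}
If $\pi_1(M)$ is finite, or more generally has Kazhdan's property (T), then every {\bf smooth} Lorentz metric on $M$ has a compact isometry group.
\end{corollary}

This includes the finite index subgroups of $SL(k,{\bf Z})$, $k\geq 3$, treated in \cite{Z2} for analytic metrics.

\subsection{Regularity and transverse structure of the foliations}

The foliations produced by divergent sequences of a group $G$ will be called its {\bf limit foliations} (see \S\ref{limit}). A foliation is {\bf transversely projective} if it is defined by local $C^2$ submersions to $\R P^1$ which differ by elements of $PSL(2,\R)$.

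\begin{theorem}\label{structure}
Suppose that $M$ is time-oriented and $\dim M\geq 3$. Let $G$ be a closed noncompact group of isometries which preserves the time orientation and each of its own limit foliations. Then exactly one of the following holds.

\medskip\noindent
1) $G$ has two limit foliations. They are {\bf everywhere transverse}, and both are transversely projective.

\medskip\noindent
2) $G$ has one limit foliation. Near every point, its normal direction is spanned by a lightlike Killing field. Either the foliation is transversely projective, or $b_1(M)>0$.

\medskip\noindent
In both cases the limit foliations are $C^\infty$, and they are analytic if $g$ is.
\end{theorem}

A group $G$ as in the theorem exists whenever $\Isom(M,g)$ is noncompact (Proposition \ref{reduction}).

\paragraph{Earlier work.} For smooth metrics, D'Ambra's theorem was known in dimension 3, by \cite{Z1} and by Frances' classification \cite{F1}. The higher dimensional case is stated as open in \cite{F1}. Frances \cite{F2} later described the isometry group when it has a closed subgroup of exponential growth. Melnick and Pecastaing \cite{MP} extended D'Ambra's theorem to conformal groups, again for analytic metrics.

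Theorem \ref{structure} also answers two questions raised by Zeghib. It shows that the stable and unstable foliations of an isometry cannot be distinct and yet tangent somewhere, a possibility left open in \cite{Z1}. It also shows that the foliations of a bi-polarized analytic manifold are analytic for the given analytic structure, as expected in \cite{Z2}.

\paragraph{The method.} As in \cite{Gro,DA,F1,F2}, recurrence provides local Killing fields on an open dense set. In the smooth category they need not extend, and the foliation could have corners on the complement of this set. We study the Jacobi equation along the leaves. It divides the relevant leaves into two types, flat and curved. Corners can only occur along curved leaves, and we exclude them using the finiteness of the volume. A Baire argument then extends one particular Killing field, the one normal to the foliation.

The linear algebra of Proposition \ref{leaf} is a version of the warped product rigidity of He, Petersen and Wylie \cite{HPW}. The use of the Schwarzian derivative was suggested by Ghys' work on Anosov flows \cite{Ghys}.

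\paragraph{What remains open.} We do not know whether the foliation in case (2) is also transversely projective when $b_1(M)>0$. We do not treat Zeghib's question \cite{Z1} on the properness of the action of diffeomorphisms on the space of Lorentz metrics.

\section{Limit foliations}\label{limit}

From now on $M$ is time-oriented, isometries preserve the time orientation, and $\dim M\geq3$. Fix a unit timelike vector field $T$. The isometry group acts properly on the frame bundle. So $f_k\to\infty$ if and only if the hyperbolic distance $\log\Lambda$ between $T$ and $f_k^*T$ tends uniformly to infinity.

The direction fields $[f^*T]$ are uniformly Lipschitz. Indeed, the derivative of $f^*T$ has hyperbolic norm $O(\Lambda)$, and at distance $\log \Lambda$ the Klein model shrinks lengths by a factor $O(1/\Lambda)$. Thus a subsequence of $[f_k^*T]$ converges uniformly to a Lipschitz field $N$ of isotropic lines. This is the limit of the directions most contracted by $Df_k$. By \cite[Theorem 1.2]{Z1}, $N^\perp$ is tangent to a foliation $\F$ with totally geodesic leaves. We call $N$ a limit field and $\F$ a limit foliation.

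Let $n$ be the section of $N$ with $g(n,T)=-1$. Let $\ell$ be the isotropic vector in the span of $n$ and $T$ with $g(n,\ell)=1$. Vectors orthogonal to $n$ and $\ell$ are called {\bf horizontal}. Give weight $1$ to $n$, weight $0$ to horizontal vectors and weight $-1$ to $\ell$. The Cartan decomposition of $Df_k$ gives at once:

\begin{fact}\label{weights}
The components of positive total weight of a continuous invariant tensor vanish. This applies to the curvature $R$ and to its covariant derivatives.
\end{fact}

\subsection{Reduction to Theorem \protect\ref{structure}}

\begin{proposition}\label{reduction}
A noncompact isometry group contains a closed noncompact subgroup which preserves each of its own limit foliations.
\end{proposition}

\begin{proof}
It is enough to find a closed noncompact $G$ with relatively compact commutator subgroup. Indeed, for $f\in G$ we then have $f_kf=c_kff_k$ with $c_k$ bounded. So $f^*f_k^*T$ stays at bounded distance from $f_k^*T$, and the two have the same limit.

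If some isometry generates an unbounded group, take that group. Otherwise the identity component $\Isom^0$ is compact, and $\Gamma=\Isom/\Isom^0$ is an infinite torsion group.

By \cite[Theorem A]{F2}, if $\Isom$ has a closed compactly generated subgroup of exponential growth, then it is virtually an extension, by a compact group, of $PSL(2,\R)$ or of a discrete subgroup of some $PO(1,k)$. By Selberg's lemma this would give an unbounded cyclic subgroup. So the finitely generated subgroups of $\Gamma$ have subexponential growth and are amenable. They embed coarsely in a real hyperbolic space, by the derivative cocycle (\cite[\S4.1]{Gro}, \cite[\S2]{F2}). Amenable finitely generated groups with such an embedding are virtually nilpotent \cite{Tes}. So $\Gamma$ is locally finite. An infinite locally finite group has an infinite abelian subgroup \cite{HK}, and we take its preimage.
\end{proof}

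\paragraph{Proof of Theorem \ref{main}.} Pass to the time orientation cover. If $b_1>0$, which is always so for surfaces, map $\pi_1$ onto a cyclic hyperbolic group. Otherwise Proposition \ref{reduction} and Theorem \ref{structure} give a transversely projective foliation. If its holonomy group were bounded, it would be conjugate into $SO(2)$. The angular form of $\R P^1$ would then define a closed nonsingular 1-form on $M$, contradicting $b_1=0$. \hfill$\Box$

\medskip
In the rest of the article $G$ is as in Theorem \ref{structure}, and $N$ is one of its limit fields.

\subsection{The Jacobi equation along the leaves}

The field $N$ is parallel along the leaves. Hence all leafwise derivatives of $n$ and $\ell$ are smooth functions of $N(x)$, and are bounded.

The integral curves of $N$ will be called {\bf null lines}. A segment $I$ of a null line has an affine {\bf length} $|I|=\int_I du$, which is a parallel section of $N$ along $I$. It also has a {\bf size} $\int_Idu/n$, which is a number.

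In each leaf the null lines form a Riemannian foliation, with normal bundle $E=N^\perp/N$. We identify $E$ with its dual and with the horizontal bundle. An object is {\bf basic} if it is parallel along null lines. By Fact \ref{weights}, the connections of $N$ and $E$ descend to the local quotients of a leaf by null lines. The same fact shows that
$$\la PX,X'\ra=-g(R(X,\ell)n,X'),\qquad \rho=g(R(n,\ell)\ell,n)$$
are basic and independent of $\ell$. By the Bianchi identity, the curvature of $N$ along the leaves is, up to sign, $P-P^t$.

Write a leaf close to a leaf $F$ as a graph $y\mapsto\exp(s(y)\ell)$ over a piece of $F$. Put $\omega=s\,g(\ell,\cdot)\in N^*$. Since $\F$ is Lipschitz and both leaves are lightlike and totally geodesic,
\begin{equation}\label{omega}
\nabla\omega=O(s),\qquad \nabla_n\omega=O(s^2),\qquad \nabla^2\omega=\omega P+O(s^2).
\end{equation}
In the limit we obtain a positive basic solution, on the universal cover $\tilde F$, of the {\bf Jacobi equation}
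\begin{equation}\label{jacobi}
\nabla^2\psi=\psi P.
\end{equation}

Almost every leaf consists of points where $N$ is differentiable. There we define $\tau\in E$ by $\nabla_Zn\equiv-g(Z,n)\tau$ modulo $N$. Then $\tau=\nabla\psi_0/\psi_0$, where $\psi_0$ is the positive solution of (\ref{jacobi}) given by a holonomy invariant normal field. Thus $\tau$ is bounded and basic, and
\begin{equation}\label{riccati}
\nabla_X\tau+\la\tau,X\ra\tau=PX .
\end{equation}
The volume of $M$ is locally $\psi_0\,du\,d\mu\,dv$. Here $\mu$ is the Riemannian volume transverse to the null lines in a leaf, and $v$ labels the leaves.

\paragraph{Horizontal curves.} Let $\alpha:N^\perp\to N$ be the projection along the horizontal bundle. Write
$$\nabla_X\alpha=-\alpha(X)\,\tau'+A(X),$$
where $A(X)$ depends only on $X$ modulo $N$. Thus $\nabla_n\ell\equiv-\tau'$, the field $\tau'$ is bounded, and $A=O(n)$. The horizontal lift of a basic field $X$ stretches $du$ at the rate $\la\tau',X\ra$. The Ricci identity for $\alpha$ reads
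\begin{equation}\label{ricci}
\nabla_X\tau'+\la\tau',X\ra\tau'=P^tX-\partial_uA(X)\qquad(X\hbox{ horizontal and basic}).
\end{equation}
For $f\in G$, write
$$f^*n=a\,n,\qquad f^*\alpha=\alpha+\beta,\qquad B=|\beta|=b\,n,$$
where $\beta$ is a section of $E\otimes N$. Then
\begin{equation}\label{beta}
\nabla_X\beta=\alpha(X)(\tau'-f^*\tau')-\beta(X)f^*\tau'+f^*A(X)-A(X).
\end{equation}

Let $y_0,y_1$ lie on one null line, and attach to $y_i$ a projection $\alpha_i\in\{\alpha,f^*\alpha\}$. The {\bf jet} of these data is $j=(\psi,p)$, where
$$\psi=\int_{y_0}^{y_1}du,\qquad p=\int_{y_0}^{y_1}\tau'\,du-(\alpha_1-\alpha)(y_1)+(\alpha_0-\alpha)(y_0).$$
Move each $y_i$ along a curve tangent to $\ker\alpha_i$, with a common velocity $X\in E$. Such curves exist for all time, by compactness. Formulas (\ref{ricci}) and (\ref{beta}) give
\begin{equation}\label{transport}
\nabla_X\psi=\la p,X\ra,\qquad \nabla_Xp=\psi P^tX+O(n+f^*n).
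\end{equation}
The error is taken at $y_0$ and $y_1$, and is $O(n)$ if $\alpha_0=\alpha_1=\alpha$. In that case we speak of the jet of the segment $I=[y_0,y_1]$. It equals $|I|(1,\tau'_I)$, where $\tau'_I$ is the mean of $\tau'$ on $I$.

\section{Geometry of parabolic leaves}

Let $M_0$ be the set where all limit fields of $G$ coincide. It is closed and $G$-invariant. It is also saturated, since geodesic leaves which are tangent at a point are equal. We call its leaves {\bf parabolic}.

\begin{fact}\label{parabolic}
(i) As $f\to\infty$ in $G$, $(n+f^*n)/B\to0$ uniformly on $M_0$.

(ii) For every $\epsilon>0$ there is $L$ such that $n\leq\epsilon|I|$ on each null segment $I\subset M_0$ of size at least $L$. In particular, null lines in $M_0$ are complete.
\end{fact}

\begin{proof}
We have $f^*\ell=a^{-1}(\ell+\beta/n-\frac12b^2n)$. On $M_0$, both $[f^*T]$ and $[f_*T]$ tend to $N$. This means that $\max(a,b)\to\infty$ and $\max(1,b)/a\to\infty$. Hence $b\to\infty$ and $b/a\to\infty$.

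By (\ref{beta}), $|\partial_uB|\leq C$ with $C$ independent of $f$. Also $\min_In\leq|I|/L$. So on $I$ we have $n\leq(C+\max b/L)|I|/\min b$. Choose $f$, and then $L$. A half-line of finite length would have infinite size, and so would contradict this estimate.
\end{proof}

\paragraph{Limits of jets.} We shall use the following remark. Take jets at points $x_k\to x$ of $M_0$. Suppose that the errors in (\ref{transport}) are negligible compared to the jets, along all paths of bounded length. Then any normalized limit is the 1-jet of a basic solution of $\nabla^2\psi=\psi P^t$ on the universal cover of the leaf of $x$. Indeed, the transports converge to that of the exact linear system. Moreover, going round a small transverse loop displaces $y_0$ and $y_1$ only by the size of the errors, so the limit has no local holonomy.

\begin{proposition}\label{leaf}
Let $F$ be a parabolic leaf. Then $N$ is flat along $F$ and $P$ is symmetric. Let $\V$ be the space of basic solutions of (\ref{jacobi}) on $\tilde F$, and put
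$$\Pi_x=\{\nabla\psi(x):\psi\in\V,\ \psi(x)=0\}\subset E_x.$$

(i) $\Pi$ is a subbundle of rank $m=\dim\V-1\geq1$, and $P=\rho$ on $\Pi$. Every limit of $\beta/B$ at $x$, as $f\to\infty$, belongs to $\Pi_x$.

(ii) The component $\bar\tau$ of $\nabla\psi/\psi$ orthogonal to $\Pi$ does not depend on $\psi\in\V$. The bundle $\Pi$ is integrable and parallel along $\Pi^\perp$. The functions $\rho$ and $\kappa=\rho-|\bar\tau|^2$ are constant along $\Pi$. Along a geodesic of a leaf of $\Pi$, with unit velocity $e$, we have $\nabla_ee=-\bar\tau$ and $\nabla_e\bar\tau=|\bar\tau|^2e$.

(iii) Either $\kappa\equiv0$ on $F$, or $\kappa>0$ on $F$. Every positive solution satisfies $|\nabla\psi/\psi-\bar\tau|^2\leq\kappa$.
\end{proposition}

We call $F$ {\bf flat} if $\kappa\equiv0$, and {\bf curved} otherwise. On a flat leaf the positive solution is unique up to scale. From now on we trivialize $N$ along parabolic leaves by local parallel sections.

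\medskip
\begin{proof}
Let $Y$ be a limit of $\beta/B$ at $x$. By (\ref{beta}), $B$ changes by a bounded factor along bounded curves tangent to $\ker\alpha$ or to $\ker f^*\alpha$. So the remark above gives a solution with jet $(0,Y)$.

Let $S$ be $R$ or $\nabla R$, and let $S_0$ be its part of weight zero. Pull back a frame by $f$, and boost it so that its first vector is $n$. In this frame the components of weight $-1$ of $S$ are $O(a)$. Up to sign, they differ from those in the original frame by $(n\wedge\beta/n)\cdot S_0$. Fact \ref{parabolic} gives $(n\wedge Y)\cdot S_0=0$. A vector of weight zero killed by a nilpotent element of $\mathfrak{sl}_2$ is invariant. So $S_0$ is invariant under the Lorentz algebra of the span of $n,Y,\ell$.

Together with the Bianchi identity, this gives $g(R(X,X')n,\ell)=0$ for all horizontal $X,X'$, and $\la PY,Y\ra=\rho$. It also gives $Y\rho=0$, since in dimension 3 no nonzero tensor with the symmetries of $\nabla R$ is invariant. In particular $N$ is flat along $F$ and $P=P^t$.

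Take $\psi\in\V$ with jet $(0,e)$ at $x$. Differentiating (\ref{jacobi}) gives
$$R^E(X,X')e=\la X,e\ra PX'-\la X',e\ra PX.$$
This is orthogonal to $e$, so $e\wedge Pe=0$. Hence $P$ is scalar on $\Pi$, and the scalar is $\rho$. This proves (i).

Let $\psi_0$ be a positive solution and put $\tau=\nabla\psi_0/\psi_0$. The sections $e=\nabla\psi-\psi\tau$, $\psi\in\V$, span $\Pi$ and satisfy
\begin{equation}\label{pi}
\nabla_Xe=-\la e,X\ra\tau .
\end{equation}
So $\Pi$ is integrable, parallel along $\Pi^\perp$, and umbilical with mean curvature $-\bar\tau$. Differentiating $\nabla\psi/\psi$, for the solution with jet $(1,\bar\tau)$ at $x$, shows that $\nabla_e\bar\tau\in\Pi$ for $e\in\Pi$. Umbilicity then gives $\nabla_e\bar\tau=|\bar\tau|^2e$.

Put $Q(\psi)=|\nabla\psi|^2-\rho\psi^2$. Then $dQ(\psi)=\psi^2\varsigma$, where $\varsigma=2(P-\rho)\bar\tau-d\rho$. All the forms $\psi^2\varsigma$ are closed, so $\varsigma\wedge e=0$ for every $e\in\Pi$. If $m\geq2$ this gives $\varsigma=0$. If $m=1$ the same holds, because $\varsigma(Y)=-Y\rho=0$. Hence $d\rho$ is orthogonal to $\Pi$, which completes (ii), and $Q$ is a constant quadratic form on $\V$.

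The form $Q$ is positive definite on $\{\psi(x)=0\}$, and takes the value $-\kappa(x)$ on the orthogonal solution with jet $(1,\bar\tau)$. So the sign of $\kappa$ is constant. Along a geodesic of $\Pi$, every $\psi\in\V$ satisfies $\ddot\psi=\kappa\psi$. Positivity on the whole line forces $\kappa\geq0$ and $|\dot\psi|\leq\sqrt\kappa\,\psi$.
\end{proof}

\begin{fact}\label{pinned}
The functions $m$ and $\kappa$ are upper semicontinuous on $M_0$. Near $x\in M_0$, on the set where $m=m(x)$, the objects $\Pi$, $\bar\tau$ and $\kappa$ are restrictions of smooth functions of $N(y)\in{\bf P}TM$.
\end{fact}

\begin{proof}
A jet comes from $\V$ if and only if its transports along all broken geodesics of the leaf are killed by the curvature of the linear system. Finitely many independent linear conditions of this kind define $\V$ at $x$. Written in a parallel frame, they make sense for all isotropic lines near $N(x)$, and depend smoothly on the line. Their kernel contains $\V$ at nearby points, with equality where $m=m(x)$. Finally, $|\bar\tau|$ is the least $|p|$ such that $(1,p)$ comes from $\V$, so it is lower semicontinuous.
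\end{proof}

\begin{fact}\label{means}
Consider the means $\tau'_I$ over null segments in $M_0$ whose sizes tend to infinity. Consider also the vectors $\tau_\omega=\nabla\omega/\omega$ at points of $M_0$ as $s\to0$. Each limit of these vectors is $\nabla\psi/\psi$ for a positive solution $\psi$ on a parabolic leaf. In particular their squared norms are at most $\rho+o(1)$, uniformly.
\end{fact}

This follows from (\ref{omega}), Fact \ref{parabolic}(ii) and the remark on limits of jets. The last assertion comes from Proposition \ref{leaf}(iii).

\section{Curved leaves and finiteness of the volume}

Consider the bundle of unit vectors $e\in\Pi$ over a curved leaf. Let $\varphi^t$ be the horizontal lift of the geodesic flow of $\Pi$. It preserves $\kappa$ and permutes the null lines, along which $e$ is taken parallel. By Proposition \ref{leaf}(ii) it preserves the transverse Liouville measure, which we also call $\mu$.

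Fix $c>0$ and work where $\kappa\geq c$. For a jet $j=(\psi,p)$ put
$$\lambda_e(j)=\rho\psi-\la p,\bar\tau-\sqrt\kappa\,e\ra,\qquad j^+=(1,\bar\tau+\sqrt\kappa\,e).$$
Along an orbit, the exact system is $\dot\psi=\la p,e\ra$, $\nabla_ep=\rho\psi e$. It has the solutions $\exp(\pm\sqrt\kappa t)(1,\bar\tau\pm\sqrt\kappa e)$. It also has the bounded solutions $(|\bar\tau|^2,\rho\bar\tau)$ and $(0,p)$ with $p$ parallel and orthogonal to $e$ and $\bar\tau$. These span all solutions. Hence $\dot\lambda_e=\sqrt\kappa\lambda_e$, and
\begin{equation}\label{mode}
j(t)=\exp(\sqrt\kappa t)\,\frac{\lambda_e(j(0))}{2\kappa}\,j^++O(|j(0)|)\qquad(t\geq0),
\end{equation}
with a constant independent of $t$. If $|p|^2\leq\rho+o(1)$, then
\begin{equation}\label{sign}
\lambda_e(1,p)+\lambda_{-e}(1,p)=2(\rho-\la p,\bar\tau\ra)\geq\kappa-o(1).
\end{equation}
We put $c_1=c/5$, and write $\lambda_e(I)$ for the value of $\lambda_e$ on the jet of a segment $I$.

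\subsection{Doubling of null segments}

\begin{fact}\label{doubling}
There are numbers $t_0$ and $L$, and a class of {\bf good} pairs $(I,e)$, with the following properties.

(i) If $I$ has size at least $L$ and $\lambda_e(I)\geq c_1|I|$, then $(I,e)$ is good.

(ii) A good segment has size at least $1$.

(iii) If $(I,e)$ is good, then its image by $\varphi^{t_0}$ contains two good segments with disjoint interiors, each of length at least $|I|$.
\end{fact}

\begin{proof}
We choose $\delta<1$ small, then $t_0$ large, and then $f\in G$ large. Call $(I,e)$ good if $\lambda_e(I)\geq c_1|I|$ and $B\leq\delta|I|$ on $I$. Fact \ref{parabolic} gives (i) and (ii). Below, the constants depend only on $M$ and $c$, and $\Theta=\exp(\sqrt\kappa t_0)$.

Take two curves above the geodesic of $e$, issued from points of $I$, and each tangent to $\ker\alpha$ or to $\ker f^*\alpha$. Their initial jet is $O(|I|)$. Along them $B$ grows at most by the factor $\exp(Ct_0)$. So for $f$ large the errors in (\ref{transport}) contribute at most $|I|$, and
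\begin{equation}\label{step}
j(t_0)=\Theta\,\frac{\lambda_e(j(0))}{2\kappa}\,j^++O(|I|).
\end{equation}

Let $I^0$ and $I^1$ be the images of $I$ at time $t_0$ along the two kinds of curves. By (\ref{step}), $|I^0|\geq(\Theta/C-C)|I|$. The two curves issued from one endpoint of $I$ have an initial jet of norm at most $\delta|I|$. So they end at most $C(\delta\Theta+1)|I|$ apart. Hence $I'=I^0\cap I^1$ has length at least $\Theta|I|/C$.

A point $y\in I'$ is the common end of two curves, one of each kind, issued from $I$. For these curves the first component of $j(t_0)$ vanishes. Then (\ref{step}) gives $B(y)=O(|I|)$.

Each half $J$ of $I'$ is the image of a subsegment of $I$ under $\varphi^{t_0}$. So (\ref{step}) gives $\lambda_e(J)=2\kappa|J|+O(|I|)$. For $t_0$ large, both halves are therefore good and longer than $I$.
\end{proof}

\subsection{Border leaves are flat}

A leaf $F$ of a closed saturated set $\Sigma$ is a {\bf border leaf} if some transverse arc issuing from $F$ has no other point in $\Sigma$.

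\begin{proposition}\label{border}
A parabolic leaf which is a border leaf of a closed saturated set is flat.
\end{proposition}

\begin{proof}
Suppose that the border leaf $F$ of $\Sigma$ is curved. Choose $c$ so that $F_c=F\cap\{\kappa>2c\}$ is nonempty. Changing the signs of $n$ and $\ell$ if needed, we assume that $\ell$ points into the gap.

For $y\in F$, let $s(y)$ be the first $r>0$ with $\exp(r\ell)\in\Sigma$, truncated at a small constant. The open arcs of this kind are disjoint. So $s$ is integrable on $F$, for the volume $d\mu\,du/n$. In particular the sets $\{s\geq\delta\}$ have finite volume. Where $s$ is small, it is the graph function of a nearby leaf, and we use the notation of (\ref{omega}). Note that $s=\omega n$.

\medskip\noindent
{\bf Step 1.} {\it Where $s$ is small,}
\begin{equation}\label{second}
\partial_u(1/\omega)=\la\tau',\tau_\omega\ra-\tfrac12|\tau_\omega|^2-\tfrac12\rho+O(s).
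\end{equation}
For this computation, rescale $n$ and $\ell$ so that $n$ is parallel along the null line. Use a parallel frame along the geodesic $\exp(r\ell)$. Moving its origin along the null line gives a Jacobi field, whose value at $r=s$ is
$$J=n-s\tau'-\tfrac12s^2R(n,\ell)\ell+O(s^3).$$
The isotropic normal of the nearby leaf is $n'=n+p-\frac12|p|^2\ell$, with $p=-s\tau_\omega+O(s^2)$ horizontal. The tangency condition $g(J+(\partial_us)\ell,n')=0$ is (\ref{second}).

\medskip\noindent
{\bf Step 2.} {\it Suppose that $\inf_{F_c}s=0$. Fix $\epsilon>0$, and then $L$ large. There are segments $I\subset F_c$ of size $L$, on which $s$ is arbitrarily small, with $|\tau'_I-\tau_\omega|\leq\epsilon$.}

On such a segment $\tau_\omega$ is constant up to $o(1)$, by (\ref{omega}). So the mean of (\ref{second}) is
$$-\tfrac12|\tau'_I-\tau_\omega|^2-\tfrac12(\rho-|\tau'_I|^2)+o(1).$$
Suppose that the claim fails for all segments in $\{s<\delta'\}$, with $\delta'$ small. By Fact \ref{means}, $1/\omega$ then decreases by at least $\epsilon^2|I|/4$ along each of them.

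Follow a null line backwards from a point of $F_c$ where $s$ is very small. After length $u$ we have $1/\omega\geq\epsilon^2u/4$, while $n=o(u)$ by Fact \ref{parabolic}(ii). By induction over consecutive segments of size $L$, the function $s=\omega n$ stays below $\delta'$ and tends to $0$. This holds uniformly for the lines through a small transverse disc. So these half-lines sweep out a subset of $F$ with bounded multiplicity.

But they are complete, and $|\partial_u(1/\omega)|\leq C$ by (\ref{second}). So $\int\omega\,du=\infty$ on each of them. This contradicts the integrability of $s$.

\medskip\noindent
{\bf Step 3.} {\it Along an orbit of $\varphi^t$ on which $s$ stays small, the inequality $\lambda_e(1,\tau_\omega)\geq c_1$ persists, and $\omega(t)\geq\omega(0)/C$.}

Put $r=\lambda_e(1,\tau_\omega)$. By (\ref{omega}),
$$\dot r=(\sqrt\kappa-\la\tau_\omega,e\ra)\,r+O(s).$$
Also $r\geq\frac12|\tau_\omega-(\bar\tau-\sqrt\kappa e)|^2-o(1)$, by Fact \ref{means}. So if $r=c_1$, then $\la\tau_\omega,e\ra<0$ and $\dot r>0$. Finally $r\omega$ increases, since its derivative is $(\sqrt\kappa\,r+O(s))\omega$, and $r$ is bounded.

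\medskip\noindent
{\bf Step 4.} {\it Contradiction.}

Take a segment $I\subset F_c$ of size $L$. If $\inf_{F_c}s=0$, take it as in Step 2. By (\ref{sign}), for a suitable $e$ we have $\lambda_e(I)\geq c|I|/2$. In the case of Step 2 we also have $\lambda_e(1,\tau_\omega)\geq c/2$ on $I$. With $c_1$ in place of $c/2$, these inequalities hold for a family $D$ of nearby pairs. The measure $\mu(D)$ is bounded below, and the multiplicity of the family is bounded above, in terms of $L$ and $c$ only.

Iterate Fact \ref{doubling}. Each member of $D$ has a binary tree of descendants, with $2^k$ good segments at time $kt_0$. The flow is injective and preserves $\mu$. If $s$ is bounded below on $F_c$, then $F_c$ has finite volume. Taking $D$ inside $F_c$, we get $2^k\leq C$ for all $k$, which is absurd.

Otherwise fix $\delta$ so small that Step 3 applies where $s\leq\delta\exp(Ct_0)$. Call a descendant lost if it meets $\{s\geq\delta\}$. It then contains a piece of size 1 in the set $\{s\geq\delta/C\}$, which has finite volume. So the integral over $D$ of the number of lost segments of generation $k$ is at most a constant $C'$, independent of $k$ and $I$.

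No segment is lost before a generation $k_1$, which is as large as we wish if $s$ is small enough on $I$. The proportion of branches which are ever lost is then at most $\sum_{k\geq k_1}C'2^{-k}/\mu(D)<1/2$. On every segment $J$ of the other branches, $\int_J\omega\,du$ is bounded below independently of $k$, by Step 3 and Fact \ref{doubling}(iii). Summing over generation $k$ gives $\int_Fs\geq{\rm const}\cdot2^k$ for all $k$. This is impossible.
\end{proof}

\subsection{Regularity near a curved leaf}

\begin{proposition}\label{open}
Suppose that $M_0=M$ and that some leaf is curved. Then there is a nonempty open set on which $N$ is smooth, $m=1$, and $|\tau-\bar\tau|^2=\kappa>0$.
\end{proposition}

\begin{proof}
Let $F$ be curved and $x\in F$. By semicontinuity, $m\geq m(x)$ on the closure $\bar F$, with equality near $x$. By Fact \ref{pinned}, the leaves of $\bar F$ near $x$ are curved. None of them is a border leaf, so $\bar F$ is a neighborhood of $x$. Thus there is an open saturated set of curved leaves on which $m$ is constant. Its sphere bundle carries the flow $\varphi^t$ and has finite volume.

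By (\ref{sign}) and continuity, there is an open family $D$ of good pairs $(I,e)$, now transverse to the null lines in $M$. For almost every member of $D$ the solution $\psi_0$ is defined. If $\tau\neq\bar\tau-\sqrt\kappa e$, then $\lambda_e(1,\tau)>0$, so $\psi_0\to\infty$ along the orbit. By Fact \ref{doubling}, $|\varphi^{kt_0}I|\geq|I|$. But $\int_D\psi_0\,|\varphi^tI|\,d\mu\,dv$ is bounded by a multiple of the total volume. By Fatou's lemma, $\tau=\bar\tau-\sqrt\kappa e$ almost everywhere on $D$.

This forces $m=1$. By Fact \ref{pinned}, it also says that $N$ solves a smooth differential equation along transversals. So $N$ is smooth on an open set.
\end{proof}

\section{Two limit foliations. Proof of the first case of Theorem \protect\ref{structure}}

Suppose that $M_0\neq M$, and let $U$ be a component of $M-M_0$. Since the volume is finite, a subgroup of finite index of $G$ preserves $U$. It has the same limit fields, so we assume that $G$ preserves $U$.

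Three invariant isotropic directions, distinct on an open set, would define an invariant timelike field there. By recurrence this is impossible. So on $U$ there are exactly two limit directions, $N_1=N$ and $N_2$. Let ${\cal C}$ be the spacelike bundle orthogonal to both. Choose sections $n_i$ of $N_i$ with $g(n_1,n_2)=1$, and let $\xi,\nu$ be the 1-forms dual to $n_1,n_2$. Then
\begin{equation}\label{frame}
\nabla n_1=\theta\otimes n_1-\xi\otimes\tau_1,\qquad \nabla n_2=-\theta\otimes n_2-\nu\otimes\tau_2,
\end{equation}
where $\tau_1,\tau_2$ are bounded measurable invariant sections of ${\cal C}$.

\paragraph{Regularity on $U$.} We use Hopf's argument. Let $f_k$ have limit field $N_1$. When $x$ and $f_k(x)$ lie in a fixed compact subset of $U$, the derivative $Df_k$ is a large boost contracting $N_1$. Let $y$ be the image of $x$ by a fixed short time of the flow of $n$. Outside a set of small measure, both $f_k(x)$ and $f_k(y)$ lie in a compact set on which $\tau_i$ is continuous, by Lusin's theorem. They are joined by a null segment whose size tends to $0$. Since $Df_k$ is isometric on ${\cal C}$, the section $\tau_i$ is parallel in ${\cal C}$ along $N_1$. Using $f_k^{-1}$ gives the same along $N_2$.

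Along ${\cal C}$, the $\tau_i$ satisfy (\ref{riccati}), with $P^t$ in place of $P$ for $\tau_2$. Thus all the derivatives of $(N_1,N_2,\tau_1,\tau_2)$ are smooth functions of these quantities. They are therefore smooth on $U$, and analytic if $g$ is.

\paragraph{The projective structure.} Put $\eta=\theta+\tau_1$, $\eta'=-\theta+\tau_2$, $\sigma=\tau_1+\tau_2$ and $z=\tau_2-\tau_1$. By (\ref{frame}),
$$d\xi=\eta\wedge\xi,\qquad d\nu=\eta'\wedge\nu.$$
The form $d\eta$ is $G$-invariant, hence invariant under boosts by recurrence, and $d\eta\wedge\xi=0$. So $d\eta=k\,\xi\wedge\nu$. The invariant function $k$ is constant along $N_1$ and $N_2$, and $d^2\eta=0$ gives $dk=-k\sigma$. Consequently
$$d\xi=\eta\wedge\xi,\qquad d\eta=\xi\wedge(k\nu),\qquad d(k\nu)=-\eta\wedge(k\nu).$$
These are the Maurer--Cartan equations of $\mathfrak{sl}(2,\R)$, with $\xi$ nonsingular. So the first foliation is transversely projective on $U$, and by symmetry so is the second.

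Similarly $d\eta'=k'\xi\wedge\nu$, with $dk'=-k'\sigma$. We have $d\sigma=(k+k')\xi\wedge\nu$, and $\sigma$ is locally exact wherever $k$ or $k'$ is nonzero. So $d\sigma=0$. Evaluating on $(n_1,n_2)$ gives $\la\sigma,z\ra=0$. A computation from (\ref{frame}) now gives
\begin{equation}\label{gauss}
\rho=d\theta(n_2,n_1)+\la\tau_1,\tau_2\ra=k+\tfrac14|\sigma|^2-\tfrac34|z|^2 .
\end{equation}
In particular $k$ is bounded.

\paragraph{Transversality everywhere.} It remains to show that $M_0$ is empty. If not, it has a border leaf $F$. Take a null geodesic $\gamma(t)$, transverse to $F$ at $t=0$, which lies in a component $U$ for small $t>0$.

Write the ${\cal C}$-component of $\dot\gamma$ as $Y/\vartheta$, with $|Y|=1$ and $\vartheta>0$. Then $2\xi(\dot\gamma)\nu(\dot\gamma)=-\vartheta^{-2}$. Since $N_1$ and $N_2$ merge at $t=0$, we have $\vartheta\to0$. In the bundle ${\cal C}$, the geodesic equation and (\ref{riccati}) give
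$$\dot\vartheta=\tfrac12\la\sigma,Y\ra,\qquad \vartheta\dot Y=-\tfrac12(\sigma-\la\sigma,Y\ra Y),$$
$$\vartheta\dot\sigma=(P+P^t)Y-\la\tau_1,Y\ra\tau_1-\la\tau_2,Y\ra\tau_2 .$$
The first equation and $dk=-k\sigma$ show that $k\vartheta^2$ is constant. As $k$ is bounded, $k=0$ along $\gamma$. Differentiating again and using (\ref{gauss}), we find
$$\vartheta\ddot\vartheta=\la PY,Y\ra-\rho-\tfrac34|z|^2-\tfrac14\la z,Y\ra^2 .$$

Let $Y_i$ be the vector of $Y+N_i$ orthogonal to $\dot\gamma$. These unit vectors are bounded as $t\to0$, and $g(Y_1,Y_2)=-1$. By Fact \ref{weights}, $R$ is invariant under the boosts of $N_1\oplus N_2$. This gives
$$|g(R(Y_1,\dot\gamma)\dot\gamma,Y_1)|=\vartheta^{-2}|\la PY,Y\ra-\rho|.$$
The left side is bounded, so $\ddot\vartheta\leq C\vartheta$. Since $\vartheta>0$ and $\vartheta(0)=0$, the derivative $\dot\vartheta$ has a positive limit at $0$.

Now $2\dot\vartheta=g(\tau_1,Y_1)+g(\tau_2,Y_2)$, and $Y_1+Y_2\to0$. So along a sequence $t\to0$, $\tau_1$ and $\tau_2$ have different limits in $E$. These limits come from two non-proportional positive solutions of (\ref{jacobi}) on $\tilde F$. Hence $F$ is curved, which contradicts Proposition \ref{border}. Thus $U=M$, and we are in case (1).

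\section{One limit foliation. The lightlike Killing field}

From now on $M_0=M$.

\subsection{Local Killing fields}\label{killing}

We use Gromov's Frobenius theorem (\cite[\S1.6]{Gro}, see also \cite{Pec}). Consider a smooth metric together with smooth vector fields or plane fields. There is an open dense set of {\bf generic} points, near which the Lie algebra $\g$ of local Killing fields of the structure is locally constant. At a generic point $x$, an element of $\mathfrak{so}(T_xM)$ which kills the covariant derivatives of $R$ and of the fields, up to some finite order, is the derivative of an element of $\g$ vanishing at $x$.

We apply this to $(g,N,\Pi)$, on an invariant open set where $N$ and $\Pi$ are smooth.

\begin{fact}\label{isotropy}
For almost every generic $x$, there is $X\in\g$ with $X(x)=0$ and $\nabla X(x)=n\wedge Y$, for some unit vector $Y\in\Pi_x$.
\end{fact}

\begin{proof}
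Let $S$ be the algebraic group stabilizing the finite order data at $x$. By recurrence there are $f_k\to\infty$ with $f_k(x)\to x$. Algebraic orbits are locally closed, so $Df_k(x)$ is the product of an element of $S$ and a bounded element.

The group $S$ acts by similarities on the Euclidean space of isotropic directions other than $N$. Let $S_u$ be its subgroup of translations. Then $S/S_u$ is reductive, so $S$ preserves an affine subspace directed by $S_u$. Hence $\beta/n\in S_u+O(1+a)$. By Fact \ref{parabolic}, any limit $Y$ of $\beta/B$ lies in $S_u$. It lies in $\Pi_x$ by Proposition \ref{leaf}.
\end{proof}

\paragraph{Some formulas.} Where $N$ is smooth, choose a local first integral $v$ of $\F$, and put $F_s=\{v=s\}$. Choose $w>0$ with $d\log w=2\tau$ along the leaves. Let $K$ be the section of $N$ dual to $w\,dv$. Along the leaves $\nabla_XK=\la\tau,X\ra K$, so we may identify $K$ and $\sqrt w$ with $\psi_0$. It follows that
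$$L_Kg=2h\,w\,dv^2$$
for some function $h$. Rescaling $K$ by a function of $v$ adds a function of $v$ to $h$. So {\it $N$ is locally spanned by a Killing field if and only if $h$ is constant along the leaves.}

For $X\in\g$, put $\bar X=Xv$, and define $\chi_X$ by $[X,K]=\chi_XK$. Both are functions of $v$, and $\chi_X=X\log w+\bar X'$. Applying $L_X$ to $L_Kg$ gives
\begin{equation}\label{h}
Xh+\bar X'h=\chi_X' .
\end{equation}
Let $\g_0=\{X\in\g:\bar X=0\}$. Shrinking the generic set, we assume that the algebra of fields $\bar X\partial_v$ is locally either zero or transitive. By Lie's classification, a zero of order 3 of $\bar X$ then forces $X\in\g_0$.

Let $\h_s$ be the space of $X\in\g$ such that $X=\phi K$ on $F_s$, with $\phi$ basic. For such $X$ we have $\chi_X(s)=\bar X(s)=\bar X'(s)=0$. Also $\phi\psi_0$ solves (\ref{jacobi}), because $X$ is a Jacobi field along the geodesics of $F_s$. The Killing equation gives
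\begin{equation}\label{first}
X\equiv-(v-s)\,w\nabla\phi+O((v-s)^2)\quad\hbox{modulo }N.
\end{equation}

The field of Fact \ref{isotropy} fixes the quotient of its leaf by null lines to first order at $x$, hence identically. So it belongs to $\h_s$, with $\phi(x)=0$ and $\nabla\phi(x)\neq0$. On $F_s$, equation (\ref{h}) reads $\phi\,Kh=\chi'_X(s)$. So $Kh(x)=0$, and by continuity $Kh\equiv0$. Hence $\chi'_X(s)=0$ for all $X\in\h_s$. By (\ref{first}), this means that
\begin{equation}\label{bar}
\bar X''(s)=2w\la\tau,\nabla\phi\ra .
\end{equation}

Finally, suppose that $Z\in\h_s$ equals $K$ on $F_s$. Then $Z\in\g_0$ by (\ref{bar}). Expanding the equation $L_{Z-K}g=-2hw\,dv^2$ gives
\begin{equation}\label{Z}
Z=K-(v-s)hK+\tfrac12(v-s)^2w\nabla h+\cdots
\end{equation}
The omitted terms are of order 2 along $N$, and of order 3 modulo $N$.

We shall also use Killing transport. The pair $(X,\nabla X)$ of a Killing field is parallel for a smooth linear connection on $TM\oplus\mathfrak{so}(TM)$, defined on all of $M$.

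\subsection{The case of a curved leaf}

Let $W$ be the interior of the set where the conclusions of Proposition \ref{open} hold. It is nonempty, invariant and saturated. The last condition is preserved along leaves because it says that $Q(\psi_0)=0$.

Let $\mathfrak a_s$ be the space of $X\in\h_s$ with $\phi\psi_0\in\V$. By Fact \ref{isotropy}, used at two points of a leaf, and by continuity, $\mathfrak a_s$ has dimension 2 on the generic set. Let $K_s\in\mathfrak a_s$ correspond to $\phi=1$.

By (\ref{Z}), $\partial_sK_s\in\g_0$ equals $hK$ on $F_s$. So $h\psi_0$ solves (\ref{jacobi}), and $\la\tau,\nabla h\ra=0$ by (\ref{bar}). By density these equations hold on all of $W$. Thus $h\psi_0\in\V$, so $\nabla h$ lies in the line $\Pi$. This line is not orthogonal to $\tau$, so $\nabla h=0$. We may therefore take $K$ to be Killing.

On the generic set, (\ref{bar}) shows that the fields $\bar X\partial_v$ form a copy of $\mathfrak{sl}(2,\R)$. Lift it to a Levi subalgebra of $\g$. This subalgebra permutes the spaces $\mathfrak a_s$. The line $\mathfrak a_s/\R K$ maps isomorphically onto a nilpotent line of $\mathfrak{sl}(2,\R)$, so it is a highest weight line of weight 2. Hence $\mathfrak n=\sum_s\mathfrak a_s$ is an ideal of dimension 4, and $\mathfrak n/\R K\simeq\mathfrak{sl}(2,\R)$.

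The 1-jets of the elements of $\mathfrak a_s$ along $F_s$ are determined by $\V$. They form a smooth bundle over all of $W$. Add to it its first two transverse derivatives for Killing transport. By (\ref{first}) and (\ref{bar}), extended by continuity, the resulting bundle has rank at least 4 everywhere. On the generic set it is the parallel bundle $\mathfrak n$. So it has rank 4 and is parallel on all of $W$. This gives a locally constant sheaf $\mathfrak n$ of Killing fields on $W$, and $\mathfrak n/\R K$ defines a transverse projective structure.

\paragraph{$W$ is all of $M$.} Otherwise, take a transverse arc with parameter $v\in[0,1]$, contained in $W$ except at $v=0$. Continue $\mathfrak n$ along the arc. By Killing transport, the norms of the 1-jets at its different points are uniformly equivalent norms on $\mathfrak n$. Since $\tau$ is bounded, $K$ is bounded away from $0$ and $\infty$ on the arc. So is $w$, and all the functions $\bar X=g(X,K)/w$ are bounded.

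In an angular projective coordinate $\Phi(v)$, these functions are spanned by $1/\Phi'$, $\cos\Phi/\Phi'$ and $\sin\Phi/\Phi'$. So $\Phi'$ is bounded below. Let $X_s\in\mathfrak a_s$ vanish at the point $s$ of the arc, with $|\nabla\phi|=1$ there. It stays at a definite distance from $\R K$. Hence $\bar X_s=c_s(1-\cos(\Phi-\Phi(s)))/\Phi'$, with $|c_s|$ bounded below. By (\ref{bar}),
$$2w\sqrt\kappa=|\bar X_s''(s)|=|c_s|\,\Phi'(s).$$
So $\kappa$ is bounded below on the arc. By semicontinuity the leaf at $v=0$ is curved. It is a border leaf of $M-W$, which contradicts Proposition \ref{border}.

Thus $W=M$, and case (2) holds with $\F$ transversely projective.

\subsection{The case where all leaves are flat}

Now $\bar\tau$ is continuous, because positive solutions are unique up to scale. It equals $\tau$ almost everywhere, so $N$ is $C^1$. By Fact \ref{pinned}, $N$ is smooth on the open dense set where $m$ is locally constant. Let $\Sigma$ be the set of points near which $N$ is not smooth. It is closed, saturated and nowhere dense.

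\paragraph{The Killing field on $M-\Sigma$.} Here $\tau$ is orthogonal to $\Pi$. So the fields of Fact \ref{isotropy} lie in $\g_0$, by (\ref{bar}). For an open dense set of values of $s$, the dimension of $\h_s\cap\g_0$ is locally constant. For almost every such $s$, we get a smooth family $X_s\in\h_s\cap\g_0$ with $\nabla\phi\neq0$ in $\Pi$.

By (\ref{first}), $\dot X=\partial_sX_s$ equals $w\nabla\phi$ modulo $N$ on $F_s$. Also $\chi_{\dot X}(s)=-\chi'_{X_s}(s)=0$. Hence $[\dot X,X_s]=w|\nabla\phi|^2K$ on $F_s$. The coefficient is constant by (\ref{pi}). So a multiple $Z$ of this commutator equals $K$ on $F_s$.

Since $\chi$ vanishes on $[\g_0,\g_0]$, equation (\ref{h}) gives $Zh\equiv0$. By (\ref{Z}) and $Kh=0$, the term of order 2 in $Zh$ is $\frac12(v-s)^2w|\nabla h|^2$. Hence $\nabla h=0$ on $F_s$, and by continuity on $M-\Sigma$.

So $N$ is locally spanned by a Killing field $K$ on $M-\Sigma$, with $\nabla K=\tau\wedge K$. Along any smooth transversal with parameter $t$, Killing transport gives an equation
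\begin{equation}\label{ode}
\dot\tau={\cal R}(t,N,\tau)\qquad\hbox{outside }\Sigma,
\end{equation}
where ${\cal R}$ is smooth and defined everywhere.

\paragraph{$\Sigma$ is empty.} Otherwise choose $x\in\Sigma$ at which $m|_\Sigma$ is minimal, and a short transversal through $x$. By Fact \ref{pinned}, $\tau$ agrees on $\Sigma$ with a $C^1$ function of $t$. Consider a component $\Delta$ of $\tau-\int{\cal R}\,dt$. It is continuous, it is constant on each gap of $\Sigma$, and it agrees on $\Sigma$ with a $C^1$ function $\tilde\Delta$.

A non-isolated point of $\Sigma$ is a limit of gaps with both ends in $\Sigma$. By Rolle's theorem $\tilde\Delta'$ vanishes there. It follows that $\Delta'=0$ everywhere. So (\ref{ode}) holds on the whole transversal, and $N$ is smooth near $x$. This is a contradiction.

Thus $N$ is smooth, and is locally spanned by a Killing field, on all of $M$. Killing fields of an analytic metric are analytic, so in case (2) $N$ is analytic if $g$ is.

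\section{Flat leaves. End of the proof of Theorem \protect\ref{structure}}

It remains to prove that $\F$ is transversely projective when all leaves are flat and $b_1(M)=0$.

The local Killing fields $K$ are unique up to a constant factor. Since $b_1(M)=0$, they define a global field. We choose $T$ so that $n=K$, and let $\xi$ be the 1-form dual to $K$. We extend $\alpha$ to the 1-form dual to $\ell$.

For $f\in G$, the factor $a$ is now constant. If $a\neq1$, the cocycle relation gives $b(f^k)=O(\max(1,a^k))$, which contradicts Fact \ref{parabolic}. So $G$ preserves $K$. We thus have $f^*\alpha=\alpha+\beta-\frac12b^2\xi$.

\medskip\noindent
{\bf Step 1.} {\it The flow $\phi^t$ of $K$ is relatively compact in $\Isom(M,g)$.}

On horizontal vectors, $L_K\alpha=\tau-\tau'$. So the cocycle $\beta$ of the isometry $\phi^t$ is
$$\beta_t=\int_0^t(\phi^r)^*(\tau-\tau')\,dr.$$
By Fact \ref{means} and flatness, $\beta_t=o(t)$ uniformly.

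Let $\alpha_t$ be the mean of $(\phi^r)^*\alpha$ over $[0,t]$. Then $\alpha_t(K)=1$, and $i_Kd\alpha_t$ has norm $\epsilon_t\to0$ on $T\F$. For $f\in G$ large, this gives
$$f^*\alpha_t=-\tfrac12b^2\xi+O(C_tb),\qquad |d(f^*\alpha_t)|\leq C\epsilon_tb^2+C_tb .$$
Let $f\to\infty$, and then $t\to\infty$. We see that a weak limit of $b^2\xi/\int b^2$ is a nonzero closed current. It is a transverse invariant measure for $\F$ \cite{Sul}. A noncompact leaf in its support would meet a closed transversal, on which the current would be positive. This is impossible since $b_1(M)=0$. So $\F$ has a compact leaf $F$.

Suppose that $\phi^{t_k}\to\infty$. These isometries fix $K$, so $|\beta_{t_k}|\to\infty$ uniformly. By (\ref{beta}), a subsequence of $\beta_{t_k}/\max_F|\beta_{t_k}|$ converges uniformly on $F$ to a nonzero basic section $\beta_\infty$. The flow preserves the volume of $F$, so
$$\int_F\la\beta_t,\beta_\infty\ra=t\int_F\la\tau-\tau',\beta_\infty\ra .$$
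The left side is $o(t)$, so both sides vanish. Taking $t=t_k$ gives $\int_F|\beta_\infty|^2=0$, a contradiction.

\medskip\noindent
{\bf Step 2.} {\it A Lipschitz field of isotropy directions.}

By Step 1 we can take $T$ invariant under $\phi^t$. Then $\tau'=\tau$, and
$$\nabla_Z\ell=-g(\tau,Z)\ell-\alpha(Z)\tau+{\cal A}(Z),$$
where $\tau$ and ${\cal A}(Z)$ are horizontal and ${\cal A}(K)=0$. Pull this identity back by $f$. The field $\ell$ becomes $\ell+\beta-\frac12b^2K$, and $\tau$ becomes $\tau-\la\tau,\beta\ra K$. Since $Df(\ell)=O(b)$ modulo $K$, we have $f^*{\cal A}(\ell)=O(b)$ modulo $K$. Take $Z=\ell$ and compare horizontal components. The terms $\frac12b^2\tau$ cancel, and
$$\nabla_\ell\beta=\la\tau,\beta\ra\beta+O(b).$$
The main term is parallel to $\beta$. With (\ref{beta}), this shows that the fields $\beta/b$ are uniformly Lipschitz on $M$.

Let $Y$ be a uniform limit of these fields. It is a Lipschitz unit section of $\Pi$. By (\ref{beta}) and $\la\tau,Y\ra=0$, it satisfies (\ref{pi}) along the leaves.

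The covariant derivatives of $R$ and $K$ are bounded and $G$-invariant. So, at each point, their images under the null rotations defined by $\beta$ are bounded as $f$ varies. Orbits of unipotent groups are closed. Hence $\beta$ stays at bounded distance from the stabilizer of these tensors, and $n\wedge Y$ kills them.

\medskip\noindent
{\bf Step 3.} {\it The Schwarzian derivative of the holonomy is bounded.}

Apply \S\ref{killing} to the structure $(g,K)$. Near a generic point, Step 2 gives for each $s$ a field $X_s\in\h_s$ with $\nabla\phi=Y/\sqrt w$ on $F_s$. It is defined modulo $K$, and lies in $\g_0$ by (\ref{bar}).

The spaces $\h_s\cap\g_0$ are ideals of $\g_0$. For $s'\neq s$ close to $s$, formula (\ref{first}) shows that $\h_s\cap\h_{s'}=\R K$. So $[X_s,X_{s'}]=\Omega(s,s')K$ for a constant $\Omega(s,s')$.

Let $\gamma_x$ be the null geodesic with initial velocity $\ell(x)$. Along it $g(K,\dot\gamma_x)=1$, so $\dot v=1/w$. Suppose that it meets $F_s$ at time $0$ and $F_{s'}$ at time $t$. Normalize $X_s$ and $X_{s'}$ to vanish at these two points. They are Jacobi fields along $\gamma_x$, and $\Omega=g([X_s,X_{s'}],\dot\gamma_x)$ is their Wronskian. In a parallel frame we obtain
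$$-\Omega=t\sqrt{\dot v(0)\dot v(t)}\,\Big(1-\tfrac12|Y(t)-Y(0)|^2-\tfrac16t^2g(R(Y,\ell)\ell,Y)+o(t^2)\Big).$$
On the other hand, with ${\cal S}$ the Schwarzian derivative at $0$,
$$s'-s=t\sqrt{\dot v(0)\dot v(t)}\,\Big(1-\tfrac1{12}t^2{\cal S}(v\circ\gamma_x)+o(t^2)\Big).$$

Let $F$ be a leaf in which generic points are dense. Such leaves form a residual set. Choose leaves tending to $F$ along which $(Y(t)-Y(0))/t$ converges at one point of $\tilde F$. By the linear equation (\ref{pi}), it then converges on all of $\tilde F$ to a smooth field $\zeta$. The Lipschitz constant of $Y$ gives a uniform bound for $\zeta$.

The quotient $\Omega/(s'-s)$ does not depend on $x$. So the smooth function
$$q=w^2\Big({\cal S}(v\circ\gamma_x)-2g(R(Y,\ell)\ell,Y)-6|\zeta|^2\Big)$$
is locally constant on the generic part of $\tilde F$, and hence constant. Replace $v$ by a function of $v$ whose Schwarzian at $F$ is $-q$. We get a first integral along $\tilde F$ such that
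\begin{equation}\label{bounded}
|{\cal S}(v\circ\gamma_x)|\leq C\qquad\hbox{for all }x\in\tilde F,
\end{equation}
with $C$ independent of $F$.

\medskip\noindent
{\bf Step 4.} {\it The projective structure.}

At a point of $M$, the 3-jets of first integrals modulo $PSL(2,\R)$ form an affine line, on which holonomy acts affinely. Call such a jet admissible if all its continuations along the leaf satisfy (\ref{bounded}). The admissible jets form a closed set, invariant under holonomy. It meets each fiber in a compact interval. This interval is nonempty over a dense set by Step 3, and hence everywhere.

The midpoints of these intervals give a bounded measurable projective connection on transversals, invariant under holonomy. Solving the Schwarzian equation on each transversal yields charts of class $C^{2,1}$. In these charts holonomy maps have zero Schwarzian almost everywhere, so they are projective. Thus $\F$ is transversely projective. This completes the proof of Theorem \ref{structure}, and with it that of Theorem \ref{main}. \hfill$\Box$

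\end{document}
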